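# The sharp dimension in the central limit theorem for convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** Klartag proved that typical $k$-dimensional marginals of an isotropic convex body in $\mathbb R^n$ are nearly Gaussian for $k\le cn^{\kappa}$, where $\kappa>0$ is a small constant. We determine the optimal range. It is $k=o(n^{2/3})$ in general and $k=o(n^{3/4})$ for symmetric bodies. Beyond these ranges there are bodies with no nearly Gaussian marginal at all. We also determine the optimal rate in Fisher information, with no smoothing and no logarithmic loss.

## 1. Introduction

We write $|\cdot|$ for the Euclidean (Hilbert–Schmidt) norm of a vector or tensor, $\|\cdot\|$ for the operator norm, and $\pi_E$ for orthogonal projection onto $E$. A random vector is *isotropic* if it has mean zero and identity covariance. If $Y$ has density $p$ and $\gamma$ is the standard Gaussian density on the same space, put
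$$D(Y)=\int p\log\frac p\gamma,\qquad J(Y)=\mathbb E|\nabla\log p(Y)+Y|^2 .$$
Here $J=\infty$ if $p$ is not weakly differentiable. The Pinsker, logarithmic Sobolev and Talagrand inequalities give
$$2d_{TV}(Y,\gamma)^2\le D(Y)\le J(Y)/2,\qquad W_2(Y,\gamma)^2\le 2D(Y).$$

### Previous results

Let $X$ be isotropic and log-concave in $\mathbb R^n$, and let $E$ be a uniformly random $k$-dimensional subspace. Klartag showed that $\pi_EX$ is typically close to Gaussian in total variation, first for $k\ll\log n/\log\log n$ [17] and then for $k\le cn^\kappa$ [18]. Eldan and Klartag [13] gave a pointwise version. To my knowledge, the optimal exponent has remained unknown; see [1] for a recent account. Related bounds are due to M. Meckes [22] for bodies with symmetries, and to Reeves [23] for Gaussian projections, in Wasserstein distance or after adding noise.

For $k=1$, following Bobkov, Chistyakov and Götze [6], the optimal rate $1/n$ was recently obtained by Hu [16] in $W_1$, and by Klartag [19] in Kolmogorov and $L^2$ distance.

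The slicing and thin-shell conjectures were proved by Klartag and Lehec [20, 21], and the Kannan–Lovász–Simonovits (KLS) conjecture in the recent preprints [2, 4, 24]. We use the slicing and KLS theorems as inputs.

### New results

**Theorem 1.** *There are universal constants $C,n_0$ with the following property. Let $X$ be isotropic and log-concave in $\mathbb R^n$, let $E$ be a uniformly random $k$-dimensional subspace, and put*
$$\mathcal R=\frac{k^2}{n^2}+\frac{k^3}{n^3}\,|\mathbb EX^{\otimes3}|^2+\frac{k^4}{n^3}.$$
*Then*
$$\mathbb E_E\,J(\pi_EX)\le C\mathcal R\quad(n\ge n_0,\ k\le n/2),\qquad \mathbb E_E\,D(\pi_EX)\le C\mathcal R\quad(1\le k\le n).$$
*Moreover $\mathcal R\le Ck^3/n^2$. In particular,*
$$\mathbb E_E\,d_{TV}(\pi_EX,\gamma)\le C\,\frac{k^{3/2}}{n},$$
*and if $X$ is symmetric the right side may be replaced by $C(k/n+k^2/n^{3/2})$.*

At $k=1$ this gives the rate $1/n$ in total variation. At $k=n$ the entropy bound is the slicing theorem.

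A quadratic form on $\mathbb R^n$ is a multiple of $|x|^2$ on some subspace of dimension at least $n/2$. Applying Theorem 1 in such a subspace gives a measure-theoretic Dvoretzky theorem.

**Corollary 2.** *Let $X$ be centered and log-concave in $\mathbb R^n$, let $0<\varepsilon<1$, and let $k\le c(\varepsilon n)^{2/3}$. Then there are a $k$-dimensional subspace $E$ and $r>0$ with $d_{TV}(\pi_EX,N(0,rI_E))\le\varepsilon$. For symmetric $X$ it suffices that $k\le c\min(\varepsilon n,\sqrt\varepsilon\, n^{3/4})$.*

Both exponents and both Fisher information rates are optimal.

**Theorem 3.**

*(a) If $X$ has independent centered standard exponential coordinates, then $\mathbb E_EJ(\pi_EX)\ge ck^3/n^2$. If $X$ is uniform on the isotropic cube, then $J(\pi_EX)\ge c(k^2/n^2+k^4/n^3)$ for every $k$-dimensional $E$.*

*(b) For each $n$ there is an isotropic convex body in $\mathbb R^n$ such that, for $0<\delta<1$, every marginal of dimension $k\ge C_\delta n^{2/3}$ is at total variation distance more than $1-\delta$ from every Gaussian law. The cube has the same property for $k\ge C_\delta n^{3/4}$.*

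In total variation we control the exceptional subspaces only by Markov's inequality, whereas in its smaller range [18] gives an exponentially small exceptional set. In $W_2$ an exponential bound does follow. The map $U\mapsto W_2(\pi_{\mathbb R^k}UX,\gamma)$ is $1$-Lipschitz on $SO(n)$, so concentration of measure gives
$$\mathbb P_E\big(W_2(\pi_EX,\gamma)>C\sqrt{\mathcal R}+t\big)\le Ce^{-cnt^2}.$$

### Method

We reveal the coordinates of $X$ in a random orthonormal basis, one at a time. This is subspace localization in the terminology of Chen and Eldan [10], a discrete relative of Eldan's stochastic localization [12]. The mean Fisher information equals $k$ times that of the $k$-th coordinate given the earlier ones.

Section 3 describes the effect of conditioning exactly on one random coordinate. Section 4 turns this into inequalities for the conditional mean, covariance and third cumulant. We follow the covariance through traces of spectral functions, as in Guan's work [15]. Our functions grow only linearly, so a crude bound on the top eigenvalue suffices. Section 5 sums the inequalities, and Section 6 proves Theorem 3.

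## 2. Preliminaries

We write $a\lesssim b$ for $a\le Cb$. Constants may depend on fixed orders of moments, derivatives and tensors, but never on the dimension or the measure. Marginals and conditionals of log-concave densities are log-concave. We use four further facts.

**(F1) KLS** [2, 4, 24]. If $W$ is isotropic and log-concave, then $\operatorname{Var}\psi(W)\le C\,\mathbb E|\nabla\psi(W)|^2$.

**(F2) Slicing** [20]. An isotropic log-concave density on $\mathbb R^m$ is bounded by $C^m$.

**(F3) Polynomials** [7, 9]. If $Y$ is log-concave and $F$ is a nonzero polynomial of degree at most $d$, then
$$\|F(Y)\|_p\le C_{p,d}\|F(Y)\|_2,\qquad \mathbb P\big(|F(Y)|\le t\|F(Y)\|_2\big)\le C_dt^{1/d}.$$
The first inequality extends to tensor-valued polynomials by Minkowski's inequality. It extends to homogeneous polynomials on the sphere by comparison with a Gaussian vector.

**(F4) Bobkov's inequality** [5]. For every log-concave $Y$, centered or not, the Poincaré constant is at most $C\operatorname{Var}(|Y|^2)^{1/2}$. In particular $\|\operatorname{Cov}Y\|^2\lesssim\operatorname{Var}(|Y|^2)$.

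Let $W$ be isotropic and log-concave, and let $\Lambda(y)=\log\mathbb Ee^{\langle y,W\rangle}$. Its cumulant tensors are $\kappa_q=\nabla^q\Lambda(0)$. Its symmetric *Appell tensors* $P_q$ are defined by
$$e^{\langle y,x\rangle-\Lambda(y)}=\sum_{q\ge0}\frac{\langle P_q(x),y^{\otimes q}\rangle}{q!}.$$
Thus $P_1(x)=x$, $P_2(x)=x\otimes x-I$, and $\mathbb EP_q(W)=0$ for $q\ge1$. We write $T(T')$ for the contraction of a symmetric tensor $T$ with a tensor $T'$ of no greater order. Then $\nabla\langle P_q,T\rangle=q\,T(P_{q-1})$.

Appell polynomials also appear in the proof of KLS in [2]. The next two lemmas are simple consequences of KLS. The second is a variant of Fathi's higher-order Stein kernels [14].

**Lemma 4.** *We have $\|\langle P_q(W),T\rangle\|_2\lesssim|T|$ for every $q$-tensor $T$. Also $|\kappa_q(T)|\lesssim|T|$ for every tensor $T$ of order $i$, where $1\le i<q$.*

*Proof.* We may take $T$ symmetric. The first claim follows from (F1) by induction on $q$. Hence $\Gamma_{ij}=\mathbb EP_i(W)\otimes P_j(W)$ has bounded norm as a bilinear form on $i$-tensors and $j$-tensors. Now
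$$\sum_{i,j\ge0}\frac{\langle\Gamma_{ij},x^{\otimes i}\otimes y^{\otimes j}\rangle}{i!\,j!}=e^{\Lambda(x+y)-\Lambda(x)-\Lambda(y)}.\tag{1}$$
Take logarithms and compare terms of bidegree $(i,q-i)$. As a bilinear form on symmetric tensors, $\kappa_q$ is a universal finite linear combination of tensor products of the $\Gamma$'s. Operator norms multiply under tensor products, which proves the second claim. ∎

In particular $|\kappa_3|^2=\sum_i|\kappa_3(e_i)|^2$ is at most a constant times the dimension. This gives $\mathcal R\lesssim k^3/n^2$. The sharp bound on $|\kappa_3|$ is due to Chen and Klartag [11].

**Lemma 5.** *For a square-integrable function $F$ of $W$ and $r\ge1$, there is an $r$-tensor-valued function $\tau$ of $W$ with $\|\tau\|_2\lesssim\|F\|_2$ such that*
$$\mathbb EF\psi=\sum_{j<r}\frac{\langle\mathbb EFP_j,\mathbb E\nabla^j\psi\rangle}{j!}+\mathbb E\langle\tau,\nabla^r\psi\rangle$$
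*for all smooth $\psi$ whose derivatives have polynomial growth.*

*Proof.* Put $\psi_0=\psi-\sum_{j<r}\langle P_j,\mathbb E\nabla^j\psi\rangle/j!$. Then $\mathbb E\nabla^i\psi_0=0$ for $i<r$, and $\nabla^r\psi_0=\nabla^r\psi$. Applying (F1) $r$ times gives $\|\psi_0\|_2\lesssim\|\nabla^r\psi\|_2$. So $\nabla^r\psi\mapsto\mathbb EF\psi_0$ is a well-defined linear functional of norm $\lesssim\|F\|_2$. Apply the Riesz representation theorem. ∎

## 3. Conditioning on one random direction

In Sections 3 and 4, $X=A^{1/2}W$ is a centered log-concave vector in $\mathbb R^m$, with $W$ isotropic and $A$ positive definite. The tensors $P_q,\kappa_q$ are those of $W$. Let $L^m$ be the supremum of the density of $X$. Call the law of $X$, or any translate of it, *regular* if
$$L\le C_0,\qquad \operatorname{tr}A\le C_0m,\qquad\|A\|\le m^{2/3}.$$
The universal constant $C_0$ is fixed in Section 5.

Let $\theta$ be uniform on $S^{m-1}$ and independent of $X$. Put
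$$\eta=\langle X,\theta\rangle,\quad v=A^{1/2}\theta,\quad\sigma=|v|,\quad\alpha=1+\|A\|,\quad\omega^2=\alpha/m .$$
Let $f$ be the density of $\eta$ given $\theta$, and put $h_j=(-1)^jf^{(j)}(\eta)/f(\eta)$.

**Convention.** For a random tensor $\Xi$, the notation $\Xi=O(a)$ means that for every $p<\infty$ there are $C_p,m_p$ such that $(\mathbb E|\Xi|^p)^{1/p}\le C_pa$ whenever $m\ge m_p$. By Hölder's inequality, $O(a)O(b)=O(ab)$. Only finitely many exponents are needed in the end, and they determine $n_0$.

In the regular case $\sigma=O(1)$, and $B=A/m$ satisfies $|B|^2\le\|B\|\operatorname{tr}B\lesssim\omega^2$. The tensor $\mathbb Ev^{\otimes j}$ vanishes for odd $j$. For even $j$ it is a bounded multiple of the symmetrization of $B^{\otimes j/2}$. Hence
$$|\mathbb Ev^{\otimes j}|\lesssim\omega^{j/2},\qquad\omega\lesssim m^{-1/6}.\tag{2}$$

For a real function $F$ of $X$, write $\varphi_F(s)=\mathbb E[Fe^{is\eta}\mid\theta]$.

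**Lemma 6.** *Regularity is not assumed here. For fixed $q,j,p$ and all sufficiently large $m$,*
$$\mathbb E\int_{\mathbb R}|s|^q|\varphi_F(s)|^2ds\lesssim L^{q+1}\|F\|_2^2,\tag{3}$$
*the density $f$ is almost surely $C^j$, and*
$$\|h_j\|_p\lesssim(1+L+\operatorname{tr}A/m)^{C_{j,p}}.\tag{4}$$
*In the regular case, therefore, $h_j=O(1)$ and $\sigma^{-1}=O(1)$.*

*Proof.* Replace $\theta$ by $g\sim N(0,I/m)$. By scaling, this multiplies the left side of (3) by $\mathbb E|g|^{-q-1}\ge1$. Let $X'$ be an independent copy of $X$ and let $d=|X-X'|/\sqrt m$. The Gaussian version equals
$$\int|s|^q\,\mathbb E\big[F(X)F(X')e^{-s^2d^2/2}\big]ds=c_q\,\mathbb E\big[F(X)F(X')d^{-q-1}\big].$$
The density bound gives $\mathbb P(d\le t)\le(CLt)^m$. So $\|d^{-q-1}\|_2\lesssim L^{q+1}$ for large $m$, and (3) follows by Cauchy–Schwarz.

Take $j\ge 1$, $p$ an integer, and $r=2jp$. By (3) and Fourier inversion, $f$ is almost surely $C^r$, and $M=\sup|f^{(r)}|$ satisfies $\mathbb EM^2\lesssim(1+L)^{2r+3}$. Since $f$ is unimodal, each $t$ is the endpoint of a half-line on which $f\le f(t)$. The Landau–Kolmogorov inequality on that half-line gives $|f^{(j)}(t)|\lesssim f(t)^{1-j/r}M^{j/r}$. Therefore
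$$\int|f^{(j)}/f|^pf\lesssim M^{1/2}\int f^{1/2}\lesssim M^{1/2}(1+\sigma^2)^{1/2}.$$
Averaging over $\theta$ proves (4). Finally, $\mathbb E[\eta h_1\mid\theta]=1$ implies $\sigma^{-2}\le\mathbb E[h_1^2\mid\theta]$. ∎

For the rest of Sections 3 and 4 we assume that $X$ is regular.

**Lemma 7.** *Fix an integer $p\ge2$ and let $r=1000p$. For large $m$ and every real polynomial $F$ in $W$ of degree at most $3$,*
$$\Big\|\mathbb E[F\mid\theta,\eta]-\sum_{j<r}c_jh_j\Big\|_p\lesssim m^{-5}\|F\|_2,\qquad c_j=\frac{\langle\mathbb EFP_j,v^{\otimes j}\rangle}{j!}.$$

*Proof.* Assume $\|F\|_2=1$. Lemma 4 gives $|c_j|\lesssim\sigma^j\le m^{j/2}$. Put
$$u(t)=f(t)\,\mathbb E[F\mid\theta,\eta=t]-\sum_{j<r}(-1)^jc_jf^{(j)}(t).$$
By Lemma 5 with $\psi(x)=e^{is\langle v,x\rangle}$, its Fourier transform is
$$\hat u(s)=\varphi_F(s)-\sum_{j<r}c_j(is)^j\varphi_1(s)=(is)^r\,\mathbb E\big[\langle\tau,v^{\otimes r}\rangle e^{is\eta}\mid\theta\big].$$
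The field $\tau$ does not depend on $\theta$. So (2) gives
$$\mathbb E|\hat u(s)|^2\le s^{2r}\langle\mathbb E\,\tau\otimes\tau,\mathbb Ev^{\otimes2r}\rangle\lesssim s^{2r}m^{-r/6}.$$
The integral of this over $|s|\le m^{1/24}$ is $\lesssim m^{-r/24}$. On $|s|>m^{1/24}$, use the first formula for $\hat u$ together with (3). This bounds the integral by a constant times $m^rm^{-q/24}$ for any fixed $q$. Taking $q=25r$, Plancherel's theorem yields $\mathbb E\int u^2\lesssim m^{-r/24}$.

The error to be estimated is $\rho=u(\eta)/f(\eta)$. By Cauchy–Schwarz,
$$\mathbb E|\rho|1_{\{|\eta|\le m^{r/48}\}}\lesssim m^{r/96}m^{-r/48}=m^{-r/96}.$$
Also $\rho=O(1)$ by (F3) and Lemma 6, and $\mathbb P(|\eta|>m^{r/48})\lesssim m^{-r/24}$. Thus $\|\rho\|_1\lesssim m^{-r/96}$. The inequality $\mathbb E|\rho|^p\le(\mathbb E|\rho|\cdot\mathbb E|\rho|^{2p-1})^{1/2}$ now gives $\|\rho\|_p\lesssim m^{-r/(192p)}\le m^{-5}$. ∎

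**Lemma 8.** *Write $\kappa_q[j]=\kappa_q(v^{\otimes j})$. Then:*

1. $\kappa_q[j]=O(1)$ *for* $1\le j<q$;
2. $\kappa_q[j]=O(\omega)$ *for* $2\le j<q$;
3. $\kappa_q[q]=O(\omega^2)$ *for* $q\ge3$;
4. $\langle\kappa_{j+2}[j],A\rangle=O(\alpha)$ *for* $j\ge1$.

*Proof.* By (F3) it suffices to bound second moments. Part 1 follows from Lemma 4. For a symmetric tensor $T$, the Poincaré inequality on the sphere gives
$$\mathbb E\big|T(v^{\otimes j})-T(\mathbb Ev^{\otimes j})\big|^2\lesssim\omega^2\,\mathbb E|T(v^{\otimes(j-1)})|^2.\tag{5}$$

For part 2, the fluctuation is bounded by (5) and part 1. The mean is bounded by Lemma 4 and (2).

For part 3, the fluctuation is bounded by (5) and part 2. The mean vanishes for odd $q$. For even $q\ge4$ it is a bounded multiple of $\langle\kappa_q(B),B^{\otimes(q/2-1)}\rangle$, whose absolute value is $\lesssim|B|^{q/2}\lesssim\omega^2$.

For part 4, the tensor $T=\kappa_{j+2}(A)$ has $|T|\lesssim|A|\lesssim m\omega$. By (5) and (2), $T(v^{\otimes j})=O(\omega|T|)=O(\alpha)$. ∎

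Put $\mu_q=\mathbb E[P_q(W)\mid\theta,\eta]$, $N=\kappa_3(v)$ and $A'=\operatorname{Cov}(X\mid\theta,\eta)$.

**Proposition 9.** *We have $\mu_1,\mu_2,\mu_3=O(1)$, and*
$$h_1=\eta/\sigma^2+O(\omega^2),\tag{6}$$
$$\mu_1=\eta v/\sigma^2+O(\omega),\tag{7}$$
$$\operatorname{Cov}(W\mid\theta,\eta)=I-v\otimes v/\sigma^2+h_1N+O(\omega),\tag{8}$$
$$\operatorname{tr}A'-\operatorname{tr}A=O(\alpha).\tag{9}$$

*Proof.* Fix $p$ and apply Lemma 7 to each entry of $P_q$, for $q\le3$. Up to an error of $L^p$ norm $\lesssim m^{-3}$,
$$\mu_q=\sum_{j<r}\frac{h_j}{j!}\,\mathbb E_W\big[P_q\langle P_j,v^{\otimes j}\rangle\big].$$
The expectations on the right have norm $\lesssim\sigma^j$ by Lemma 4. So $\mu_q=O(1)$.

Differentiate (1) once and twice in $x$ at $x=0$. The results are $\nabla\Lambda(y)$ and $\nabla^2\Lambda(y)-I+\nabla\Lambda(y)^{\otimes2}$. Put $u_j=\kappa_{j+1}[j]/j!$. With the same errors,
$$\mu_1=\sum_{1\le j<r}h_ju_j,\qquad\mu_2=\sum_{1\le j<r}\frac{h_j}{j!}\kappa_{j+2}[j]+\sum_{i,l\ge1,\ i+l<r}h_{i+l}\,u_i\otimes u_l .$$
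Here $u_1=v$. Lemma 8 now gives
$$\mu_1=h_1v+O(\omega),\qquad\eta=\langle\mu_1,v\rangle=h_1\sigma^2+O(\omega^2),$$
$$\mu_2=h_1N+h_2\,v\otimes v+O(\omega),\qquad\langle\mu_2,A\rangle=O(\alpha).$$
The first line proves (6) and (7).

The conditional covariance of $W$ is $I+\mu_2-\mu_1\otimes\mu_1$. Pairing it with $A$ proves (9). It also equals
$$I+h_1N+(h_2-h_1^2)\,v\otimes v+O(\omega).$$
Its pairing with $v\otimes v$ is zero, because $\langle W,v\rangle=\eta$. Since $\langle Nv,v\rangle=O(\omega^2)$, we get $h_2-h_1^2=-\sigma^{-2}+O(\omega)$. This proves (8). ∎

## 4. One-step inequalities

For $\lambda\ge0$ put $z=(\lambda-1)/(\lambda+1)$ and
$$g_2(\lambda)=\frac{z^2}{1-z}=\frac{\lambda-1}2-z,\qquad g_4(\lambda)=\frac{z^4}{1-z}=\frac{\lambda-1}2-z-z^2-z^3.$$
Both functions are nonnegative and grow linearly. They vanish at $\lambda=1$ to orders $2$ and $4$ respectively. We have
$$g_2(\lambda)=\frac{(\lambda-1)^2}{2(\lambda+1)},\qquad g_2'(\lambda)=\frac{z(2-z)}2,\qquad g_4'(\lambda)=\frac{z^3(4-3z)}2 .$$

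Put $R=(I+A)^{-1}$, $S=(AR)^{1/2}$ and $Z=I-2R=z(A)$. These matrices commute and have operator norm at most $1$. Let $\nu$ be the law of $a+X$, where $a\in\mathbb R^m$. Associate with $\nu$ the quantities
$$\Phi=\operatorname{tr}g_2(A),\quad\Psi=\operatorname{tr}g_4(A),\quad Q=|A-I|^2,\quad T=\operatorname{tr}(A-I),\quad K=|S^{\otimes3}\kappa_3|^2.$$
Thus $K$ is the squared norm of the third cumulant of $R^{1/2}X$. With or without regularity, $K\lesssim m$.

Let $\nu'$ be the conditional law of $\pi_{\theta^\perp}(a+X)$ given $(\theta,\eta)$. We denote its mean by $a'$. Its associated quantities, computed in $\theta^\perp$, are also marked with primes.

**Proposition 10.** *If $\nu$ is regular and $m$ is large, then*
$$\mathbb EK'\le K+C,\tag{10}$$
$$\mathbb E\Phi'\le\Phi+C(1+\Phi+K)/m,\tag{11}$$
$$\mathbb E\Psi'\le\Psi-cQ/m+C(1+\Phi)/m,\tag{12}$$
$$\mathbb E|a'|^2\le|a|^2+C(1+Q)/m,\qquad\mathbb E(T')^2\le T^2+C(1+Q),\tag{13}$$
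$$\mathbb E(\langle a,\theta\rangle+\eta-h_1)^2\lesssim|a|^2/m+(1+Q+T^2)/m^2.\tag{14}$$

We first need a deterministic matrix inequality.

**Lemma 11.** *Let $\hat A$ be positive semidefinite, $\Delta=\hat A-A$, and $H=R^{1/2}\Delta R^{1/2}$. Put $\mathcal B_q=\operatorname{tr}[g_q(\hat A)-g_q(A)-g_q'(A)\Delta]$. Then*
$$\mathcal B_2\le2|H|^2,\qquad\mathcal B_4\lesssim(1+|H|)^6\big(|ZH|^2+\operatorname{tr}H^4\big).$$

*Proof.* Let $\hat R=(I+\hat A)^{-1}=R^{1/2}(I+H)^{-1}R^{1/2}$. For even $q$,
$$\hat R=R^{1/2}\sum_{i<q}(-H)^iR^{1/2}+E_q,\qquad E_q=R^{1/2}H^q(I+H)^{-1}R^{1/2}\succeq0 .$$
Since $R\preceq R^{1/2}(I+\hat A)R^{1/2}=I+H$, we have $\operatorname{tr}E_q\le\operatorname{tr}H^q$. The first claim follows because $\mathcal B_2=2\operatorname{tr}E_2$.

Write $g_4(\lambda)=(\lambda-1)/2+G(1/(1+\lambda))$, where $G$ is a cubic polynomial. Dropping $E_4$ from $\hat R$ changes $\operatorname{tr}G(\hat R)$ by at most $C(1+|H|)^6\operatorname{tr}H^4$. What remains is
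$$\operatorname{tr}G\big(\tfrac12(I-Z)(I-H+H^2-H^3)\big).$$
Expand this as a linear combination of traces of words in $Z$ and $H$, with universal coefficients. The words with at most one letter $H$ cancel in $\mathcal B_4$.

The remaining words of length at most three contribute $c_1\operatorname{tr}H^2+c_2\operatorname{tr}ZH^2+c_3\operatorname{tr}H^3$. In dimension one, $\mathcal B_4$ vanishes to order four at $(Z,H)=(0,0)$, because $g_4$ does so at $1$. Hence $c_1=c_2=c_3=0$.

Every other word is of one of three types.

- It has exactly two $H$'s and at least two $Z$'s. Diagonalizing $Z$ bounds its trace by $|ZH|^2$.
- It has exactly three $H$'s and at least one $Z$. Hölder's inequality for Schatten norms bounds its trace by $|ZH|(\operatorname{tr}H^4)^{1/2}$.
- It has between four and nine $H$'s. Its trace is bounded by $(1+|H|)^5\operatorname{tr}H^4$.

Adding these bounds proves the second claim. ∎

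*Proof of Proposition 10.* Use the notation of Lemma 11 with $\hat A=A'+\theta\otimes\theta$. Since $A'\theta=0$,
$$\Phi'=\operatorname{tr}g_2(\hat A),\qquad\Psi'=\operatorname{tr}g_4(\hat A),\qquad T'-T=\operatorname{tr}\Delta.$$
Let $b=\mathbb E[X\mid\theta,\eta]=A^{1/2}\mu_1$. The law of total covariance gives
$$\mathbb E\Delta=\mathbb E[\theta\otimes\theta-b\otimes b].\tag{15}$$
By (7), and because $\mathbb E[\eta\mu_1\mid\theta]=v$,
$$b=\eta A\theta/\sigma^2+A^{1/2}\rho,\qquad\rho=O(\omega),\qquad\mathbb E[\eta\rho\mid\theta]=0.\tag{16}$$

**Step 1: proof of (13) and (14).** Note that $\alpha^2\lesssim1+Q$. Write $b=\eta\theta+b^\perp$, where $b^\perp\perp\theta$. Since $\pi_{\theta^\perp}A\theta=\pi_{\theta^\perp}(A-I)\theta$, (16) and (F3) give
$$\mathbb E|b^\perp|^2\lesssim Q/m+\alpha\omega^2\lesssim(1+Q)/m.$$
Now $a'=\pi_{\theta^\perp}a+b^\perp$ and $\mathbb E[b^\perp\mid\theta]=0$. This proves the first part of (13).

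By (15), $\mathbb E(T'-T)=-T/m-\mathbb E|b^\perp|^2$. By (9), $T'-T=O(\alpha)$. Since $|T|\lesssim m$, expanding the square proves the second part.

By (6), $\eta-h_1=\eta(1-\sigma^{-2})+O(\omega^2)$. Also $\sigma^2-1=\langle(A-I)\theta,\theta\rangle$ has second moment $(T^2+2Q)/(m(m+2))$. With (F3), this proves (14).

**Step 2: the size of $H$.** Put $\epsilon^2=(1+\Phi)/m$, so that $\omega\lesssim\epsilon\lesssim1$. Let $w=R^{1/2}\theta$. The vector $Sv-w=R^{1/2}(A-I)\theta$ has second moment $2\Phi/m$. Hence
$$Sv=w+O(\epsilon),\qquad\sigma^2-1=\langle Sv-w,(I+A)^{1/2}\theta\rangle=O(\epsilon).\tag{17}$$
By (8) and (17),
$$H=w\otimes w+S(\mu_2-\mu_1\otimes\mu_1)S=h_1SNS+O(\epsilon).\tag{18}$$

Choose an orthonormal eigenbasis $(e_l)$ of $A$. Let $\lambda_l,s_l,z_l$ be the corresponding eigenvalues of $A,S,Z$, and put $N_l=\kappa_3(e_l)$. Lemma 4 and the symmetry of $\kappa_3$ give $|N_l|\lesssim1$ and $\sum_lN_l^2\preceq CI$. We have $\lambda_l\lesssim s_l^2+g_2(\lambda_l)$ and $z_l^2\le2g_2(\lambda_l)$. Therefore
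$$\mathbb E|SNS|^2=\frac1m\sum_l\lambda_l|SN_lS|^2\lesssim\frac{K+\Phi}m,$$
$$\mathbb E|ZN|^2=\frac1m\sum_l\lambda_l|ZN_l|^2\lesssim\frac{\operatorname{tr}Z^2+\Phi}m\lesssim\epsilon^2.$$
The matrix $\mathbb EN^2=m^{-1}\sum_l\lambda_lN_l^2$ has operator norm $\lesssim\omega^2$ and trace $\lesssim1$. The formula for fourth moments on the sphere, together with $\operatorname{tr}[(N_iN_l)^2]\le\operatorname{tr}N_i^2N_l^2$, gives
$$\mathbb E\operatorname{tr}N^4\le3\operatorname{tr}\big[(\mathbb EN^2)^2\big]\lesssim\omega^2.$$
Using (F3) and (18), we conclude that
$$|H|^2=O(K/m+\epsilon^2),\qquad|ZH|^2+\operatorname{tr}H^4=O(\epsilon^2).\tag{19}$$
In particular $H=O(1)$.

**Step 3: proof of (11) and (12).** Let $g$ be $g_2$ or $g_4$, and put $G=g'(A)(A^2-I)\succeq0$. Since $\lambda g'(\lambda)\ge-C$, (15) and (16) give
$$\mathbb E\operatorname{tr}g'(A)\Delta\le-\mathbb E\frac{\langle G\theta,\theta\rangle}{\sigma^2}+\mathbb E\big[(1-\sigma^{-2})\langle g'(A)\theta,\theta\rangle\big]+C\omega^2.$$
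The middle term is $\lesssim\epsilon^2$, by (17) and because $|g'(A)\theta|\lesssim|Z\theta|=O(\epsilon)$.

For the first term, we have $\mathbb E\langle G\theta,\theta\rangle=\operatorname{tr}G/m$ and
$$\mathbb E\,\sigma^2\langle G\theta,\theta\rangle\le3\operatorname{tr}A\operatorname{tr}G/m^2\lesssim\operatorname{tr}G/m.$$
Cauchy–Schwarz then gives $\mathbb E\,\sigma^{-2}\langle G\theta,\theta\rangle\ge c\operatorname{tr}G/m$. Thus
$$\mathbb E\operatorname{tr}g'(A)\Delta\le-c\operatorname{tr}G/m+C\epsilon^2.$$
Together with Lemma 11 and (19), this proves (11).

For $g=g_4$ we have $Q\lesssim\operatorname{tr}G+\Phi$. Indeed, $g_4'(\lambda)\ge1/54$ for $\lambda\ge2$, and $(\lambda-1)^2\le6g_2(\lambda)$ for $\lambda\le2$. So (12) follows in the same way.

**Step 4: proof of (10).** Let $\Theta=S^{\otimes3}\kappa_3$. Define a symmetric matrix $\Gamma$ by $\langle\Gamma e,e\rangle=|\Theta(e)|^2$. By Lemma 4, $\|\Gamma\|\lesssim1$. Consequently
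$$|(G\otimes I\otimes I)\Theta|\lesssim|G|\quad\text{for every matrix }G.\tag{20}$$
Take logarithms in the identity $\mathbb E[e^{\langle y,W\rangle-\Lambda(y)}\mid\theta,\eta]=\sum_q\langle\mu_q,y^{\otimes q}\rangle/q!$. It follows that the conditional third cumulant of $SW=R^{1/2}X$ is $\Theta+M$, where
$$M=S^{\otimes3}\big(\mu_3-3\operatorname{Sym}(\mu_2\otimes\mu_1)+2\mu_1^{\otimes3}\big)=O(1).$$
We have $\mathbb E\mu_2=0$ and $\mathbb E\mu_3=0$. Using $|\Theta(e)|\lesssim|e|$ and the exact formula in (18), we obtain
$$|\mathbb E\langle\Theta,M\rangle|\lesssim\mathbb E\big(|\mu_1||\mu_2|+|\mu_1|^3\big)\lesssim1,\qquad|\mathbb E\operatorname{tr}\Gamma H|\lesssim1.\tag{21}$$

The matrices $(I+H)^{-1/2}R^{1/2}$ and $(I+\hat A)^{-1/2}$ differ by an orthogonal factor on the left. Hence
$$K'=|\Theta'|^2,\qquad\text{where}\quad\Theta'=\big((I+H)^{-1/2}\big)^{\otimes3}(\Theta+M).$$
Moreover, $\Theta'$ is the third cumulant of a log-concave vector with covariance at most $I$. So $|\Theta'(e)|\lesssim|e|$.

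Let $\Pi$ be the spectral projection of $H$ onto the eigenvalues below $-1/2$. Its rank is at most $4|H|^2$. Put $G=(I-\Pi)(I+H)^{-1}-I$. Then
$$K'\le|(I-\Pi)^{\otimes3}\Theta'|^2+C|H|^2=\langle\Theta+M,(I+G)^{\otimes3}(\Theta+M)\rangle+C|H|^2.$$
Inspecting eigenvalues shows that $\|G\|\le1$, that $|G|\le2|H|$, and that $G+H$ has trace norm at most $8|H|^2$. Expand the inner product, using (20) for the terms with at least two factors among the $G$'s and $M$'s. This gives
$$K'\le K+2\langle\Theta,M\rangle-3\operatorname{tr}\Gamma H+C(|M|^2+|H|^2).$$
Take expectations and apply (21). ∎

## 5. Proof of Theorem 1

Now $X$ is isotropic and log-concave in $\mathbb R^n$, with $n$ large and $k\le n/2$. Let $\theta_1,\dots,\theta_n$ be a uniformly random orthonormal basis, independent of $X$, and put $\xi_i=\langle X,\theta_i\rangle$.

For $0\le j\le k$, let $\mathcal F_j$ be the $\sigma$-field generated by $(\theta_i,\xi_i)_{i\le j}$. Let $V_j=\{\theta_1,\dots,\theta_j\}^\perp$, which has dimension $m=n-j\ge n/2$. Let $\nu_j$ be the conditional law of $\pi_{V_j}X$ given $\mathcal F_j$, and mark its associated quantities with the subscript $j$.

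Given $\mathcal F_j$, the direction $\theta_{j+1}$ is uniform on the unit sphere of $V_j$ and independent of $X$. So the passage from $\nu_j$ to $\nu_{j+1}$ is the step studied in Section 4.

### The conditional laws are almost always regular

By (F1) and (F3), $|X|^2-n=O(\sqrt n)$. We have
$$\operatorname{tr}A_j+|a_j|^2\le\mathbb E[|X|^2\mid\mathcal F_j]=n+O(\sqrt n).\tag{22}$$
The difference $|X|^2-|\pi_{V_j}X|^2$ is $\mathcal F_j$-measurable. So (F4) gives
$$\|A_j\|^2\lesssim\mathbb E\big[(|X|^2-n)^2\mid\mathcal F_j\big],\qquad\text{and hence}\qquad\|A_j\|=O(\sqrt n).\tag{23}$$

For a fixed basis, let $p_j$ be the density of $(\xi_1,\dots,\xi_j)$, with $p_0=1$. By (F2),
$$L_j^m\le C^n/p_j(\xi_1,\dots,\xi_j).$$
Log-concavity gives $\sqrt{p_j(y)p_j(y_0)}\le p_j((y+y_0)/2)$. Also $\sup p_j\ge(2\pi e)^{-j/2}$, because the Gaussian maximizes entropy. Therefore $\int\sqrt{p_j}\le2^j(\sup p_j)^{-1/2}\le C^j$, and
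$$\mathbb EL_j^{m/2}\le C_1^{m/2}\tag{24}$$
for a universal constant $C_1$.

Fix $C_0=\max(eC_1,4)$. By (22)–(24) and Markov's inequality,
$$\mathbb P(\nu_j\text{ is not regular})\lesssim n^{-20}.$$
By (22), each of $K_j,\Phi_j,\Psi_j,Q_j,T_j^2,|a_j|^2$ is $O(n^2)$. By (4), (22) and (24), the variable $h_1$ at each step is $O(1)$, and so is $\xi_j$. By Cauchy–Schwarz, the irregular event therefore contributes at most $Cn^{-8}$ when we take total expectations in (10)–(14). This error is absorbed in the constant terms.

### Summing the steps

Put $s=|\mathbb EX^{\otimes3}|^2$. Initially $K_0=s/8$, while $a_0,\Phi_0,\Psi_0,T_0$ all vanish. By (10),
$$\mathbb EK_j\lesssim s+j.$$
Since $(1+C/n)^k\lesssim1$, inequality (11) then gives
$$\mathbb E\Phi_j\lesssim j(s+j)/n.$$
Sum (12) over $j<k$ and use $\Psi_k\ge0$. This yields
$$U:=\sum_{j<k}(1+\mathbb EQ_j)\lesssim\sum_{j<k}(1+\mathbb E\Phi_j)\lesssim k+\frac{k^2(s+k)}n.$$
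By (13), $n\,\mathbb E|a_{k-1}|^2+\mathbb ET_{k-1}^2\lesssim U$. Trivially $1+\mathbb EQ_{k-1}\le U$.

In the step from $\nu_{k-1}$ to $\nu_k$ we have $\langle a,\theta\rangle+\eta=\xi_k$ and $h_1=-\partial_k\log p_k(\xi_1,\dots,\xi_k)$. Thus (14) gives
$$\mathbb E\big(\xi_k+\partial_k\log p_k(\xi_1,\dots,\xi_k)\big)^2\lesssim U/n^2.$$
The law of the basis is invariant under permutations, so the same bound holds for each of the $k$ coordinates.

For almost every basis, Lemma 6 shows that $p_k$ has a $C^1$ version on almost every line parallel to an axis. The last bound shows that its partial derivatives are integrable. So $p_k$ is weakly differentiable, and
$$\mathbb E_EJ(\pi_EX)\lesssim\frac{kU}{n^2}\lesssim\frac{k^2}{n^2}+\frac{k^3s}{n^3}+\frac{k^4}{n^3}.$$

In this range the entropy bound follows from $D\le J/2$. If $k>n/2$ or $n<n_0$, then (F2) gives $D(\pi_EX)\lesssim k\lesssim k^4/n^3$. The total variation bounds follow from Pinsker's inequality, since $s\lesssim n$ always and $s=0$ for symmetric $X$. ∎

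## 6. Proof of Theorem 3

**Lemma 12.** *Let $Y$ be isotropic and log-concave, with cumulants $\kappa_q$.*

*(i) $J(Y)\ge c|\kappa_3|^2$. If $\kappa_3=0$, then $J(Y)\ge c|\kappa_4|^2$.*

*(ii) If $d_{TV}(Y,G)\le1-\delta$ for some Gaussian vector $G$, then $|\kappa_3|+|\kappa_4|\le C_\delta$.*

*Proof.* Let $P_q$ be the Appell tensors of $Y$.

(i) Take $q=3$ or $q=4$ respectively. Comparing generating functions shows that the $q$-th Hermite tensor equals $P_q+\kappa_q$. Hence $F=\langle P_q+\kappa_q,\kappa_q\rangle$ satisfies $\langle y,\nabla F\rangle-\Delta F=qF$, where $\Delta$ is the Laplacian. Assume $J(Y)<\infty$ and let $p$ be the density of $Y$. Integration by parts and Lemma 4 give
$$q|\kappa_q|^2=q\,\mathbb EF(Y)=\mathbb E\langle Y+\nabla\log p(Y),\nabla F(Y)\rangle\lesssim J(Y)^{1/2}|\kappa_q|.$$

(ii) Let $F=\langle P_j,T\rangle$, with $1\le j\le4$ and $|T|=1$. By Lemma 4 and Chebyshev's inequality, $|F(Y)|\le C\delta^{-1/2}$ with probability at least $1-\delta/2$. So $|F(G)|\le C\delta^{-1/2}$ with probability at least $\delta/2$. By (F3), $\|F(G)\|_2\le C_\delta$. Thus $|\mathbb EP_j(G)|\le C_\delta$ for $j\le4$. Finally,
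$$\log\sum_j\frac{\langle\mathbb EP_j(G),y^{\otimes j}\rangle}{j!}=\Lambda_G(y)-\Lambda_Y(y),$$
and $\Lambda_G$ is quadratic. Compare the terms of degrees three and four. ∎

### Product measures

Let $(\pi_{ij})$ be the matrix of $\pi_E$. For exponential coordinates,
$$|\kappa_3(\pi_EX)|^2=4\sum_{i,j}\pi_{ij}^3.$$
The off-diagonal terms have mean zero by sign symmetry, and $\mathbb E\pi_{ii}^3\ge(k/n)^3$. So the mean of this expression is at least $4k^3/n^2$.

For the cube, $\kappa_4(\pi_EX)=-\frac65\sum_i(\pi_Ee_i)^{\otimes4}$. Its squared norm is $\frac{36}{25}\sum_{i,j}\pi_{ij}^4\ge k^4/n^3$. Pairing it with the unit tensor $I_E\otimes I_E/k$ shows that its norm is also at least $k^{-1}\sum_i\pi_{ii}^2\ge k/n$.

Lemma 12 now proves part (a), and part (b) for the cube.

### A body with no Gaussian marginal above $n^{2/3}$

We may assume that $n$ is large, since otherwise the claim is vacuous for large $C_\delta$.

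**A generic tensor.** There is a symmetric $3$-tensor $\mathcal G$ on $\mathbb R^n$ such that
$$\|\mathcal G(u)\|\le C\sqrt n\,|u|\ \text{ for all }u,\qquad|\pi_E^{\otimes3}\mathcal G|\ge k^{3/2}/5\ \text{ whenever }k=\dim E\ge n^{3/5}.\tag{25}$$
To see this, take a standard Gaussian element of the space of symmetric $3$-tensors. The first property holds with probability tending to one, by a union bound over triples of points in a $1/6$-net of the sphere. It implies $|\mathcal G|\le Cn^{3/2}$.

For fixed $E$, the variable $|\pi_E^{\otimes3}\mathcal G|^2$ is chi-squared with at least $k^3/6$ degrees of freedom. It is therefore below $k^3/16$ with probability at most $e^{-ck^3}$. The rank-$k$ projections have an $n^{-2}$-net in operator norm of size at most $e^{Cnk\log n}$. A union bound over these nets and over $k\ge n^{3/5}$ proves the second property, since passing to the net changes the norm by at most $3n^{-2}|\mathcal G|$.

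**A log-concave vector with this third cumulant.** Put $M(u)=c_0\mathcal G(u)/n$. Choose the universal constant $c_0>0$ so small that $\|M(u)\|\le|u|/(2\sqrt n)$. Then also $|M(u)|\le|u|/2$.

Let $U$ be a standard Gaussian vector conditioned to lie in $[-1,1]^n$, and let $\beta^2$ be the variance of its coordinates. Given $U$, let $V\sim N(0,I+M(U))$. On $[-1,1]^n\times\mathbb R^n$, the negative logarithm of the joint density is, up to a constant,
$$\tfrac12|u|^2+\tfrac12\log\det(I+M(u))+\tfrac12\langle(I+M(u))^{-1}v,v\rangle .$$
The last term is jointly convex, being the supremum over $y$ of the affine functions $\langle v,y\rangle-\frac12\langle(I+M(u))y,y\rangle$. Since $\|M(u)\|\le1/2$, the second derivative of the middle term in a direction $e$ is at least $-2|M(e)|^2\ge-|e|^2/2$. So $(U,V)$ is log-concave.

The vectors $U/\beta$ and $V$ are isotropic and uncorrelated. Hence $X=(U/\beta+V)/\sqrt2$ is isotropic and log-concave. In $\mathbb E\langle X,x\rangle^3$, only the term that is linear in $U$ and quadratic in $V$ survives. This gives
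$$\mathbb EX^{\otimes3}=3\cdot2^{-3/2}\beta c_0\,\mathcal G/n.\tag{26}$$

**Passing to a convex body.** Let $p$ be the density of $X$. We use Ball's convex bodies [3],
$$\mathcal K_q=\Big\{x:\ q\int_0^\infty t^{q-1}p(tx)\,dt\ge p(0)\Big\}.$$
Since $X$ is centered, for $0<a\le b$ they satisfy [8, Section 2.5]
$$\frac{\Gamma(a+1)^{1/a}}{\Gamma(b+1)^{1/b}}\,\mathcal K_b\subseteq\mathcal K_a\subseteq e^{n/a-n/b}\,\mathcal K_b .$$
So each of $\mathcal K_n,\mathcal K_{n+2},\mathcal K_{n+3}$ lies in the $(1+C/n)$-dilate of each of the others. Polar coordinates give $p(0)\int_{\mathcal K_{n+j}}F=\mathbb EF(X)$ for every homogeneous polynomial $F$ of degree $j$.

Let $Y$ be uniform on $\mathcal K_{n+3}$. The cases $j=0,2,3$ of the last identity, together with the inclusions, give
$$\mathbb EY\otimes Y\preceq CI,\qquad\mathbb EY^{\otimes3}=\beta'\,\mathbb EX^{\otimes3}\quad\text{with }\beta'\ge c.$$

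Suppose that $\dim E=k\ge2n^{2/3}$ and that $\pi_EY$ is within $1-\delta$ of a Gaussian law. Let $E'=E\cap(\mathbb EY)^\perp$, which has dimension at least $k-1$. Then $\pi_{E'}Y$ is also within $1-\delta$ of a Gaussian law. It is centered and has covariance at most $CI$. By (25) and (26), its third cumulant has norm at least $ck^{3/2}/n$. Because of the covariance bound, this remains true, with a smaller $c$, after the vector is made isotropic.

Lemma 12(ii) now forces $k\le C_\delta n^{2/3}$. The property just proved is invariant under invertible affine maps, so the body may be placed in isotropic position. ∎

## References

1. M. Arnese, D. Lacker, *Approximate independence of typical marginals of high-dimensional probability measures*, arXiv:2611.07460.
2. K. Balasubramanian, S. Kasiviswanathan, *A dimension-free bound on the Poincaré constant of isotropic log-concave measures*, arXiv:2610.07728.
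3. K. Ball, *Logarithmically concave functions and sections of convex sets in $\mathbb R^n$*, Studia Math. 88 (1988).
4. P. Bizeul, B. Klartag, J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474.
5. S. Bobkov, *On isoperimetric constants for log-concave probability distributions*, Lecture Notes in Math. 1910 (2007).
6. S. Bobkov, G. Chistyakov, F. Götze, *Concentration and Gaussian Approximation for Randomized Sums*, Springer, 2023.
7. J. Bourgain, *On the distribution of polynomials on high dimensional convex sets*, Lecture Notes in Math. 1469 (1991).
8. S. Brazitikos, A. Giannopoulos, P. Valettas, B.-H. Vritsiou, *Geometry of Isotropic Convex Bodies*, AMS, 2014.
9. A. Carbery, J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett. 8 (2001).
10. Y. Chen, R. Eldan, *Localization schemes: a framework for proving mixing bounds for Markov chains*, FOCS 2022.
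11. Y. Chen, B. Klartag, *Digesting the proof of the sharp thin-shell inequality*, arXiv:2607.23307.
12. R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).
13. R. Eldan, B. Klartag, *Pointwise estimates for marginals of convex bodies*, J. Funct. Anal. 254 (2008).
14. M. Fathi, *Higher-order Stein kernels for Gaussian approximation*, Studia Math. 256 (2021).
15. Q. Guan, *A note on Bourgain's slicing problem*, arXiv:2412.09075.
16. X. Hu, *The optimal rate in the averaged random-marginal central limit theorem for log-concave measures*, arXiv:2608.01081.
17. B. Klartag, *A central limit theorem for convex sets*, Invent. Math. 168 (2007).
18. B. Klartag, *Power-law estimates for the central limit theorem for convex sets*, J. Funct. Anal. 245 (2007).
19. B. Klartag, *Revisiting the Bobkov–Chistyakov–Götze theorem on approximately Gaussian marginals*, arXiv:2610.16740.
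20. B. Klartag, J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. 35 (2025).
21. B. Klartag, J. Lehec, *Thin-shell bounds via parallel coupling*, arXiv:2507.15495.
22. M. Meckes, *Gaussian marginals of convex bodies with symmetries*, Beiträge Algebra Geom. 50 (2009).
23. G. Reeves, *Conditional central limit theorems for Gaussian projections*, arXiv:1612.09252.
24. Song and Zhang, *An $O(1)$ bound for the KLS constant*, preprint, 2026.
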